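# The Dey–Pach conjecture, point selection and k-sets via homological minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Dey–Pach conjecture: for fixed $d$ and $r$, a family of $d$-simplices on $n$ points in $\mathbb R^d$ with no $r$ vertex-disjoint members sharing an interior point has size $O(n^d)$. The main step shows that every simplicial complex of large average degree has a large complete homological minor. As consequences, the exponent in the second selection lemma drops from about $d^5$ to $d+1$, up to logarithms, and $n$ points in $\mathbb R^d$ have $O(n^{d-1/d}\log^2 n)$ halving hyperplanes. This improves the known bound for every $d\ge4$. A related argument proves Kühnel's inequality for almost embeddings into compact PL manifolds.

## 1. Results

All complexes are finite, and $f_i$ denotes the number of $i$-dimensional faces.

### Crossing simplices

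Say that $r$ full-dimensional simplices in $\mathbb R^d$ *cross* if they are pairwise vertex-disjoint and have a common interior point. Dey and Pach [DP] conjectured that the largest family of $d$-simplices on $n$ points in general position with no $r$ crossing members has size $\Theta(n^d)$. The simplices through one vertex give the lower bound.

They proved the case $r=2$. Suk [Su], working with closed simplices, proved the case $d=2$, $r=3$ and the bound $O(n^{3-1/r})$ for $d=2$. The colored Tverberg theorem gives $O(n^{d+1-1/(2r-1)^d})$ in general (see [Su]).

**Theorem 1.** Let $E$ be a finite family of $d$-simplices in $\mathbb R^d$ whose members have at most $R$ distinct $(d-1)$-faces in total. If $p$ is prime and $|E|>4(d+1)(p-1)^2R$, then some $p$ members of $E$ cross.

Take a prime $p$ with $r\le p<2r$. A family on $n$ points with no $r$ crossing members then has size at most $16(d+1)(r-1)^2\binom nd$. This proves the conjecture for all $d\ge1$ and $r\ge 2$, for open or closed simplices.

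There is also a topological version.

**Theorem 2.** Let $p$ be prime, and let $k,d\ge1$ satisfy $pk\ge(p-1)d$. Suppose $f_k(K)>4(k+1)(p-1)^2f_{k-1}(K)$. Then every continuous map $|K|\to\mathbb R^d$ sends some $p$ pairwise disjoint $k$-faces to sets with a common point.

### Point selection

Given $\varepsilon\binom n{d+1}$ simplices on $n$ points in general position in $\mathbb R^d$, the second selection lemma finds a point in $\Omega(\varepsilon^{s_d}n^{d+1})$ of them. Alon, Bárány, Füredi and Kleitman [ABFK] obtained $s_d=(4d+1)^{d+1}$. The best previous exponent for $d\ge3$ is Rubin's $(d^4+d)(d+1)+\eta$, for any $\eta>0$ [R]. In the plane, $\Omega(\varepsilon^3n^3/\log^2n)$ is known [NS].

**Theorem 3.** In this setting, some point is interior to at least
$$c_d\left(\frac{\varepsilon n}{\log^2(2/\varepsilon)}\right)^{d+1}$$
of the simplices, where $c_d>0$ depends only on $d$.

### Halving hyperplanes

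A *$j$-facet* of a set $P\subset\mathbb R^d$ in general position is an oriented $(d-1)$-simplex spanned by $P$ with exactly $j$ points strictly on its positive side. Halving hyperplanes correspond to $j=\lfloor(|P|-d)/2\rfloor$.

**Theorem 4.** For $d\ge2$ and every $j$, a set of $n$ points in general position in $\mathbb R^d$ has $O_d(n^{d-1/d}\log^2n)$ $j$-facets.

Ignoring logarithms and arbitrarily small losses, the exponents compare as follows.

| Dimension | Previous best | Theorem 4 |
|---|---|---|
| $4$ | $4-1/18$ (Sharir [Sh]) | $4-1/4$ |
| $5$ | $5-1/1300$ (Rubin [R]) | $5-1/5$ |
| $d\ge5$ | $d-1/\big(d(d-1)^4+d(d-1)\big)$ [R] | $d-1/d$ |

By [AACS], a bound $O(n^{d-\alpha})$ on halving hyperplanes gives the bound $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-\alpha})$ on $k$-sets, the $k$-point subsets cut off by half-spaces. This now holds for every $\alpha<1/d$.

The $k$-set problem itself remains open, since the known lower bound is $n^{d-1}e^{\Omega(\sqrt{\log n})}$ [To]. We do not improve the upper bounds for $d=2$ [D, O] or $d=3$ [SST].

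### Sharp bounds for two faces

An *almost embedding* is a continuous map under which disjoint faces have disjoint images.

**Theorem 5.** Let $k\ge1$. Let $M$ be a compact PL $2k$-manifold, possibly with boundary, and let $\beta=\dim H_k(M;\mathbb F_2)$.

**(a)** If a $k$-complex $K$ has an almost embedding into $M$ that is null-homotopic on the $(k-1)$-skeleton, then
$$f_k(K)\le(k+2)f_{k-1}(K)+\tbinom{2k+1}{k}\beta .$$
In particular, $f_k\le(k+2)f_{k-1}$ if $K$ almost embeds in $\mathbb R^{2k}$.

**(b)** If the $k$-skeleton of the simplex on $n\ge2k+3$ vertices almost embeds in $M$, then $\binom{n-k-2}{k+1}\le\binom{2k+1}{k}\beta$.

These are the inequalities conjectured by Grünbaum, Kalai and Sarkaria, and by Kühnel. Adiprasito [A] proved them for PL embeddings. For $k\ge3$, the Whitney trick extends this to almost embeddings in $\mathbb R^{2k}$ and, for (b), in certain orientable manifolds [PT]. For $\mathbb R^4$, a join argument gives a weaker constant; see [HNS], which also announces a sharp crossing lemma in that case. For general $M$, the previous bounds in (b) were $\beta=\Omega(n)$ [PT] and $\beta=\Omega(n^2)$ [DS]. Ours has the conjectured order $n^{k+1}$ and the conjectured constant.

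### Method

We start from the idea of Tancer's work on representability of complexes [T]. To contradict a van Kampen–Flores-type theorem, one need not construct an embedding of the forbidden complex. Any map that keeps disjoint faces disjoint suffices.

We use this idea at the level of chains, as in Wagner's homological minors [W1]. Once disjoint supports are prescribed, being a chain map is a linear condition. The new ingredient is a homogeneous linear system with few equations, every nonzero solution of which yields the required map.

## 2. Dense complexes have complete homological minors

Fix a field $\mathbb F$. Chain complexes $C(\cdot)$ are augmented by the empty face, and chain maps are required to fix the empty face.

Let $J_{k,t}$ be the join of $k+1$ sets of $t$ points. Its vertices are the pairs $(j,i)$ with $0\le j\le k$ and $0\le i<t$. Its faces are the sets of vertices with distinct first coordinates.

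**Theorem 6.** Let $k\ge1$ and $t\ge2$, and suppose $f_k(K)>(k+1)(t-1)^2f_{k-1}(K)$. Then there are pairwise disjoint vertex sets $V_{j,i}$ of $K$ and a chain map $\varphi:C(J_{k,t})\to C(K)$ such that:

$(*)$ every simplex occurring in $\varphi(\tau)$ consists of one vertex from each $V_{j,i}$ with $(j,i)\in\tau$.

The proof uses a system of parity checks in which every symbol has many disjoint recovery sets. It was suggested by codes for private information retrieval [FVY] and by Ruzsa–Szemerédi graphs with induced matchings of linear size [FHS].

**Lemma 7.** Let $V$ be a set of size $n\ge2$, let $s\ge1$, and put $N=s^{n-2}$. There are a set $B$, a map $\pi:B\to V$ with all fibres of size $N$, and an indexed family of $s^2N$ subsets of $B$, called *checks*, with the following property. Every $b\in B$ lies in checks $C_1,\dots,C_s$ such that
$$\{\pi(b)\},\ \pi(C_1\setminus\{b\}),\ \dots,\ \pi(C_s\setminus\{b\})$$
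are pairwise disjoint.

*Proof.* Let $B$ consist of the pairs $(v,[x])$, where $v\in V$ and $[x]$ is a function $x:V\setminus\{v\}\to\mathbb Z/s$ taken modulo additive constants. Put $\pi(v,[x])=v$. Each fibre has $s^{n-2}$ elements. For each of the $s^n$ functions $y:V\to\mathbb Z/s$, define the check
$$C_y=\{(v,[y|_{V\setminus\{v\}}]):y(v)=0\}.$$

Given $b=(v,[x])$ and $i\in\mathbb Z/s$, put $y_i(v)=0$ and $y_i(u)=x(u)-i$ for $u\ne v$. Then $b\in C_{y_i}$ and $\pi(C_{y_i}\setminus\{b\})=x^{-1}(i)$. These sets are pairwise disjoint and avoid $v$. ∎

*Proof of Theorem 6.* Put $s=t-1$, and apply Lemma 7 to the vertex set $V$ of $K$.

**Step 1: coloring.** Color $V$ independently and uniformly with colors $0,\dots,k$. Call a face *rainbow* if its colors are distinct. A $k$-face is rainbow with probability $\gamma=(k+1)!/(k+1)^{k+1}$, and a $(k-1)$-face with probability $(k+1)\gamma$. If $g_i$ counts the rainbow $i$-faces, then
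$$\mathbb E[g_k-s^2g_{k-1}]=\gamma\big(f_k-(k+1)s^2f_{k-1}\big)>0 .$$
Fix a coloring $V=V_0\sqcup\dots\sqcup V_k$ with $g_k>s^2g_{k-1}$.

**Step 2: a linear system.** Consider functions $\omega:B^{k+1}\to\mathbb F$ that vanish at $(b_0,\dots,b_k)$ unless $\pi(b_j)\in V_j$ for all $j$ and $\{\pi(b_0),\dots,\pi(b_k)\}\in K$. They form a space of dimension $g_kN^{k+1}$. For every $j$, every choice of $(b_l)_{l\ne j}$ and every check $C$, impose
$$\sum_{b_j\in C}\omega(b_0,\dots,b_k)=0.\tag{1}$$

This equation is trivial unless the vertices $\pi(b_l)$, $l\ne j$, form a face with $\pi(b_l)\in V_l$. A rainbow $(k-1)$-face determines its missing color $j$. Hence the number of nontrivial equations is at most
$$g_{k-1}N^k\cdot s^2N<g_kN^{k+1}.$$
So there is a nonzero solution $\omega$. After scaling, $\omega(a_0,\dots,a_k)=1$ for some $a_0,\dots,a_k\in B$.

**Step 3: disjoint supports.** Let $C_{j,1},\dots,C_{j,s}$ be the checks that Lemma 7 provides for $a_j$. Define functions on $B$ by
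$$r_{j,0}=\mathbf 1_{\{a_j\}},\qquad r_{j,i}=-\mathbf 1_{C_{j,i}\setminus\{a_j\}}\quad(1\le i\le s).$$
The sets $V_{j,i}=V_j\cap\pi(\operatorname{supp}r_{j,i})$ are pairwise disjoint. By (1), for all $j,i$ and all values of the other arguments,
$$\sum_{b_j\in B}r_{j,i}(b_j)\,\omega(\dots,b_j,\dots)=\omega(\dots,a_j,\dots).\tag{2}$$

**Step 4: the chain map.** Orient the faces of $J_{k,t}$ and the rainbow faces of $K$ by increasing color. For $\tau=\{(j,i_j):j\in I\}$, put
$$\varphi(\tau)=\sum_b\Big(\prod_{j\in I}r_{j,i_j}(b_j)\Big)\,\omega(b)\,[\pi(b_j):j\in I].$$
The sum is over $b\in B^{k+1}$ with $\omega(b)\ne0$ and $b_l=a_l$ for all $l\notin I$. This is a chain in $K$, it satisfies $(*)$, and $\varphi(\emptyset)=\emptyset$.

Delete the vertex of color $j\in I$ from every simplex in this sum. By (2), the result is $\varphi(\tau\setminus\{(j,i_j)\})$. Taking the alternating sum over $j$ gives $\partial\varphi(\tau)=\varphi(\partial\tau)$. ∎

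A complex $L$ is a *homological minor* of $K$ if some chain map $C(L)\to C(K)$ sends disjoint faces to chains with vertex-disjoint supports. The following is the higher-dimensional Mader theorem proposed by Wagner [W1, W2], who proved it for random complexes.

**Corollary 8.** If $f_k(K)>(k+1)(t-1)^2f_{k-1}(K)$, then the complete $k$-complex on $t$ vertices is a homological minor of $K$ over every field.

*Proof.* For nonempty $\tau\subseteq\{0,\dots,t-1\}$, let $J_\tau\subseteq J_{k,t}$ be induced by the vertices $(j,i)$ with $i\in\tau$. It is a join of $k+1$ nonempty sets, so it is $(k-1)$-connected. By induction on dimension, there is a chain map from the complete $k$-complex to $J_{k,t}$ that sends each $\tau$ into $C(J_\tau)$. Compose it with $\varphi$ and use $(*)$. ∎

## 3. Proofs of Theorems 1 and 2

We run the colored Tverberg argument of Živaljević and Vrećica [ZV] on chains. Let $G=\mathbb Z/p$ and $\mathbb F=\mathbb F_p$. Let $X(K)$ be the subcomplex of the join $K^{*p}$ generated by the faces $\sigma_1*\dots*\sigma_p$, where the $\sigma_i$ are pairwise disjoint $k$-faces. The group $G$ acts freely on $|X(K)|$ by cyclic shifts.

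**Lemma 9.** Suppose $f_k(K)>4(k+1)(p-1)^2f_{k-1}(K)$. Then there is no equivariant map from $|X(K)|$ to a free $G$-CW complex of dimension at most $m=p(k+1)-2$.

*Proof.* Take $\varphi$ from Theorem 6 with $t=2p-1$. Put $X=X(K)$ and $Y=X(J_{k,t})$.

The complex $Y$ is the join of $k+1$ copies of the $(2p-1)\times p$ chessboard complex, whose faces are the placements of non-attacking rooks. That chessboard complex is $(p-2)$-connected [BLVZ]. Hence $Y$ is $m$-connected.

If $\tau\subseteq\tau'$, then every simplex of $\varphi(\tau)$ is a face of a simplex of $\varphi(\tau')$. It suffices to check this in codimension one. There it follows from $\partial\varphi(\tau')=\varphi(\partial\tau')$, because by $(*)$ the images of different facets of $\tau'$ have no simplex in common.

Grade chains by the number of vertices, so that the chain complex of a join is the tensor product. Then $\varphi^{\otimes p}$ is an equivariant chain map. By $(*)$ it sends the facets of $Y$ into $C(X)$. By the previous paragraph it sends all of $C(Y)$ into $C(X)$.

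Suppose $|X|\to S$ is equivariant, where $S$ is a free $G$-CW complex of dimension at most $m$. Let $\mathcal P$ be a free resolution of $\mathbb F$ over $\mathbb F[G]$, and let $\mathcal P'$ be its part in degrees at most $m+1$. There are equivariant augmentation-preserving chain maps
$$\mathcal P'\to C(Y)\to C(X)\to C^{\rm sing}(|X|)\to C^{\rm sing}(S)\to\mathcal P .$$
The first exists because $\mathcal P'$ is free and $Y$ is $m$-connected. For the third, order the vertices of each face by a fixed order on the vertices of $K$; this ordering is $G$-invariant. The last exists because $C^{\rm sing}(S)$ is free and $\mathcal P$ is acyclic.

The composite is equivariantly chain homotopic to the inclusion $\mathcal P'\subset\mathcal P$. After tensoring with $\mathbb F$ over $\mathbb F[G]$, it therefore induces a surjection onto $H_{m+1}(G;\mathbb F)\cong\mathbb F$. But this surjection factors through $H_{m+1}(S/G;\mathbb F)=0$, a contradiction. ∎

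*Proof of Theorem 2.* Let $g:|K|\to\mathbb R^d$ be continuous. Let $W$ be the quotient of $(\mathbb R^{d+1})^p$ by its diagonal. Then $G$ acts freely on the unit sphere $S(W)$, which has dimension $(p-1)(d+1)-1$. Define an equivariant map $\Theta:|X(K)|\to W$ by
$$\Theta(\lambda_1x_1\oplus\dots\oplus\lambda_px_p)=\big(\lambda_i,\lambda_ig(x_i)\big)_{i=1}^p .$$

At a zero of $\Theta$, all $\lambda_i$ equal $1/p$ and all $g(x_i)$ coincide, which gives the required faces. If there were no zero, normalizing would give an equivariant map to $S(W)$. The inequality $pk\ge(p-1)d$ says exactly that $\dim S(W)\le m$, so this contradicts Lemma 9. ∎

*Proof of Theorem 1.* Let $K$ be the abstract complex generated by the vertex sets of the members of $E$. Take $k=d$, and let $g$ be the natural affine map. Then $\Theta$ is affine on each face of $X=X(K)$. Its zero set $Z$ meets the facet $\sigma_1*\dots*\sigma_p$ in a polytope affinely isomorphic to $\bigcap_i\operatorname{conv}\sigma_i$.

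Suppose no $p$ members of $E$ cross. Then $\dim Z\le d-1$. After an invariant polyhedral subdivision, $(|X|,Z)$ is a free $G$-CW pair.

The $d$-fold join $U=G^{*d}$ is $(d-2)$-connected, so there is an equivariant map $Z\to U$. Since the cone over $U$ is contractible, this map extends cell by cell to an equivariant map $h:|X|\to\operatorname{cone}(U)$.

The map $(\Theta,h)$ misses the point $(0,\text{apex})$. Radial projection therefore gives an equivariant map $|X|\to S(W)*U$. The target is free and has dimension
$$(p-1)(d+1)-1+d=p(d+1)-2 .$$
This contradicts Lemma 9. ∎

## 4. Point selection

We use the sampling proof of the crossing lemma, applied to $p$-fold crossings with $p$ of logarithmic size.

**Proposition 10.** Let $E$ be a nonempty finite family of $d$-simplices in $\mathbb R^d$ with at most $R$ distinct $(d-1)$-faces. Put $a=|E|/R$ and $L=\ln(3+|E|/a^{d+1})$. Then some point is interior to at least $c_d(a/L^2)^{d+1}$ members of $E$.

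*Proof.* Let $D\ge1$ be the largest number of members with a common interior point. Choose a prime $p$ with $2dL\le p\le4dL$. Put $A=4(d+1)p^2$ and $q=2A/a$. If $q\ge1$, then $a/L^2=O_d(1)$ and $D\ge1$ suffices. So assume $q<1$.

Let $\mathcal N$ be the number of crossing $p$-subsets of $E$. We first show
$$\mathcal N\le|E|^dD^{p-d}.\tag{3}$$

Shrink each simplex slightly to a compact simplex in its interior, so that every crossing $p$-subset still has a common point. No point lies in more than $D$ shrunken simplices.

For a crossing $p$-subset, let $x$ be the lexicographically smallest common point of its shrunken members. Apply Helly's theorem to these members together with the convex set $\{y:y<_{\rm lex}x\}$, as in [M, §8.1]. It shows that $x$ is already the smallest common point of some $d$ of them. There are at most $|E|^d$ choices for these $d$ members, and they determine $x$. The other $p-d$ members contain $x$. This proves (3).

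Now keep each vertex independently with probability $q$. Let $e'$, $R'$ and $\mathcal N'$ count the surviving simplices, $(d-1)$-faces and crossing $p$-subsets. Deleting one simplex from each surviving crossing subset leaves a family with no $p$ crossing members. So Theorem 1 gives
$$e'-\mathcal N'\le AR' .$$

Put $\mu=\mathbb E e'=|E|q^{d+1}$. Then $A\,\mathbb ER'\le ARq^d=\mu/2$. The members of a crossing subset are vertex-disjoint, so the subset survives with probability $q^{(d+1)p}$. Using (3),
$$\frac\mu2\le\mathbb E\mathcal N'=\mathcal Nq^{(d+1)p}\le\mu^d\big(Dq^{d+1}\big)^{p-d}.$$

We have $\mu\le(2A)^{d+1}e^L$ and $L\le p$. Hence $2\mu^{d-1}\le e^{C_dp}$ for a constant $C_d>0$. Since $p-d\ge p/2$, it follows that $Dq^{d+1}\ge e^{-2C_d}$. Finally, $1/q=\Omega_d(a/L^2)$. ∎

*Proof of Theorem 3.* Take $R=\binom nd$. Then $a=\varepsilon(n-d)/(d+1)\ge\varepsilon n/(d+1)^2$. Thus $|E|/a^{d+1}=O_d(\varepsilon^{-d})$ and $L=O_d(\log(2/\varepsilon))$. Apply Proposition 10. ∎

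## 5. Proof of Theorem 4

We follow the reduction of Bárány, Füredi and Lovász [BFL]. Project $P$ to $\mathbb R^{d-1}$ along a "vertical" direction that is parallel to no hyperplane spanned by $P$. The $j$-facets project to full-dimensional simplices.

**Claim (Lovász's lemma).** No point is interior to more than $2\binom n{d-1}$ projected $j$-facets.

To prove this, fix a set $\rho$ of $d-1$ points of $P$. Rotate an oriented hyperplane about $\operatorname{aff}\rho$ through a full turn, starting from the vertical hyperplane $H$. The flat $\operatorname{aff}\rho$ splits the rotating hyperplane into two halves. The number of points on the positive side drops by one when the first half passes a point, and rises by one when the second half does.

The $j$-facets containing $\rho$ correspond to the steps between $j$ and $j+1$. These steps alternate between down and up. The $j$-facets on one side of $H$ are the down-steps of the first half-turn and the up-steps of the second. So the numbers of $j$-facets containing $\rho$ on the two sides of $H$ differ by at most $2$.

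Now move a point in from infinity along a generic line in $\mathbb R^{d-1}$. It crosses the projection of each $\operatorname{conv}\rho$ at most once. Each crossing changes the number of projected $j$-facets containing it by at most $2$. This proves the claim for generic points, and hence for all points, since interiors are open.

Let $E$ be the family of projected simplices. Each comes from at most two $j$-facets. Apply Proposition 10 in dimension $d-1$ with $R=n^{d-1}$. We may assume $a\ge1$, so $L=O_d(\log n)$. The claim gives
$$(a/\log^2n)^d=O_d(n^{d-1}).$$
Therefore $|E|=an^{d-1}=O_d(n^{d-1/d}\log^2n)$. ∎

## 6. Proof of Theorem 5

We again use a linear system whose nonzero solutions all obstruct almost embeddings into $\mathbb R^{2k}$. For two faces, the stress equations of rigidity theory [L] give the sharp count. The idea of proving anisotropy by differentiation in characteristic $2$ is due to Papadakis and Petrotou [PP].

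Regard the vertices of $K$ as elements of $[n]$, with $n\ge2k+3$. Let $\mathbb F$ be the field of rational functions over $\mathbb F_2$ in variables $x_{i,v}$, for $i\in[2k+2]$ and $v\in[n]$. Put $u_v=(x_{i,v})_i\in\mathbb F^{2k+2}$, and $u_A=\bigwedge_{v\in A}u_v$ for $A\subseteq[n]$.

Below, $\sigma,\tau$ are $(k+1)$-subsets of $[n]$, and $\rho$ is a $k$-subset. Write $u_{\sigma,I}$ for the coordinates of $u_\sigma$, where $I$ ranges over the $(k+1)$-subsets of $[2k+2]$. Put
$$[\sigma,\tau]=u_\sigma\wedge u_\tau=\sum_Iu_{\sigma,I}\,u_{\tau,I^c}\in\mathbb F .$$
This determinant vanishes whenever $\sigma\cap\tau\ne\emptyset$.

A *stress* is a family $\omega=(\omega_\sigma)$ of elements of $\mathbb F$ such that
$$\sum_{\sigma\supset\rho}\omega_\sigma u_\sigma=0\quad\text{for every }\rho.\tag{4}$$
Let $\mathcal S$ be the space of stresses, and let $\mathcal S(K)$ consist of those supported on $K$. The sum in (4) lies in $u_\rho\wedge\mathbb F^{2k+2}$, which has dimension $k+2$. Hence
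$$\dim\mathcal S(K)\ge f_k(K)-(k+2)f_{k-1}(K).\tag{5}$$

**Step 1: a basis of $\mathcal S$.** For a $(2k+3)$-set $S$ and $v\in S$, put $\lambda^S_v=\det(u_w)_{w\in S\setminus\{v\}}\ne0$. Cramer's rule gives $\sum_{v\in S}\lambda_v^Su_v=0$. So we obtain a stress $\omega^S$ by setting $\omega^S_\sigma=\prod_{v\in\sigma}\lambda_v^S$ for $\sigma\subset S$, and $\omega^S_\sigma=0$ otherwise.

Fix a $(k+2)$-set $T\subset[n]$. We claim that a stress vanishing on all $\sigma$ disjoint from $T$ is zero. Use induction on $|\sigma\cap T|$, and apply (4) to $\rho=\sigma\setminus\{v\}$ with $v\in\sigma\cap T$. By induction, only the terms $\rho\cup\{w\}$ with $w\in T$ remain. Their wedges are linearly independent, because $|\rho\cup T|\le2k+2$. So $\omega_\sigma=0$.

For $\sigma$ disjoint from $T$, the only set disjoint from $T$ on which $\omega^{T\cup\sigma}$ is nonzero is $\sigma$ itself. These stresses therefore form a basis, and
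$$\dim\mathcal S=\tbinom{n-k-2}{k+1}.\tag{6}$$

**Step 2: a quadratic form.** For disjoint $\sigma,\tau$, let $\theta(\sigma,\tau)$ be $1$ if their elements alternate and $0$ otherwise. This is their mod $2$ intersection number when the vertices are placed in order on the moment curve in $\mathbb R^{2k}$. Summing over unordered disjoint pairs, define
$$Q(\omega)=\sum_{\{\sigma,\tau\}}\theta(\sigma,\tau)\,\omega_\sigma\omega_\tau[\sigma,\tau].$$

We show that $Q$ is additive on $\mathcal S$. By (4), each chain $c_I(\omega)=\sum_\sigma\omega_\sigma u_{\sigma,I}\,\sigma$ is a cycle. Realize two copies of the complete $k$-complex on the moment curve, with vertex $v$ at parameter $v$ in the first copy and $v+\frac12$ in the second.

For disjoint $\sigma,\tau$, the first copy of $\sigma$ and the second copy of $\tau$ have intersection number $\theta(\sigma,\tau)$. For all other pairs, $[\sigma,\tau]=0$. Hence
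$$Q(\omega+\omega')-Q(\omega)-Q(\omega')=\sum_Ic_I(\omega)\cdot c_{I^c}(\omega'),$$
where the dot is the intersection number between the two copies. Two $k$-cycles in $\mathbb R^{2k}$ have intersection number zero, so the right side vanishes.

**Step 3: $Q(\omega)\ne0$ for every nonzero stress $\omega$.** For each $v\in S$, the set $S\setminus\{v\}$ has exactly one alternating split. That split contributes $\prod_{w\in S}\lambda_w^S$ to $Q(\omega^S)$. Since $|S|$ is odd, $Q(\omega^S)=\prod_{w\in S}\lambda_w^S$.

Write $Q_\sigma=Q(\omega^{T\cup\sigma})$ for $\sigma$ disjoint from $T$. By Step 2,
$$Q\Big(\sum_\sigma\alpha_\sigma\omega^{T\cup\sigma}\Big)=\sum_\sigma\alpha_\sigma^2Q_\sigma .\tag{7}$$

Fix $\sigma$, and list $T\cup\sigma$ as $v_1,\dots,v_{2k+3}$ with $\sigma$ in the even positions. Order monomials lexicographically, reading the matrix $(x_{i,v_l})$ row by row. The leading monomial of each maximal minor is its diagonal. So the leading monomial of $Q_\sigma$ is
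$$\prod_{i=1}^{2k+2}x_{i,v_i}^{\,2k+3-i}\,x_{i,v_{i+1}}^{\,i}.$$

Let $D_\sigma=\prod_{i\text{ even}}\partial/\partial x_{i,v_i}$. The exponent $2k+3-i$ is odd for even $i$, so $D_\sigma Q_\sigma\ne0$. For $\tau\ne\sigma$ we have $D_\sigma Q_\tau=0$, because the variables of some vertex of $\sigma$ do not occur in $Q_\tau$.

In characteristic $2$, derivations commute with multiplication by squares. So if (7) vanishes, applying $D_\sigma$ gives $\alpha_\sigma=0$ for every $\sigma$.

**Step 4: the manifold.** Let $\Omega$ be the intersection form on $H_k(M;\mathbb F_2)$, which is symmetric. We use the obstruction theorem of Paták and Tancer [PT, Theorem 4], written out on cochains. Under the hypothesis of (a), it provides a linear map $\psi:C_k(K;\mathbb F_2)\to H_k(M;\mathbb F_2)$ and values $\xi(\rho,\tau)\in\mathbb F_2$ such that, for all disjoint $k$-faces $\sigma,\tau$ of $K$,
$$\theta(\sigma,\tau)=\Omega(\psi\sigma,\psi\tau)+\sum_{\rho\subset\sigma}\xi(\rho,\tau)+\sum_{\rho\subset\tau}\xi(\rho,\sigma).$$

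Substitute this into $Q(\omega)$ for $\omega\in\mathcal S(K)$. The coefficient of $\xi(\rho,\tau)$ is $\omega_\tau\sum_{\sigma\supset\rho}\omega_\sigma[\sigma,\tau]$, which is zero by (4). Only the terms involving $\Omega$ remain.

Put $b(\sigma,\tau)=\sum_{I\ni1}u_{\sigma,I}u_{\tau,I^c}$. Then $[\sigma,\tau]=b(\sigma,\tau)+b(\tau,\sigma)$. Also $b(\sigma,\sigma)=0$. Indeed, $b(\sigma,\sigma)$ is the determinant formed by the vectors $u_v$, $v\in\sigma$, and the same vectors with first coordinate set to zero. These vectors span a space of dimension at most $k+2<2k+2$.

Define $h_I(\omega)=\sum_\sigma\omega_\sigma u_{\sigma,I}\,\psi\sigma\in H_k(M;\mathbb F_2)\otimes\mathbb F$. Summing now over all ordered pairs of $k$-faces of $K$,
$$Q(\omega)=\sum_{\sigma,\tau}\omega_\sigma\omega_\tau\,b(\sigma,\tau)\,\Omega(\psi\sigma,\psi\tau)=\sum_{I\ni1}\Omega\big(h_I(\omega),h_{I^c}(\omega)\big).$$
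By Step 3, the linear map $\omega\mapsto(h_I(\omega))_{I\ni1}$ is therefore injective on $\mathcal S(K)$. Hence
$$\dim\mathcal S(K)\le\tbinom{2k+1}{k}\beta .$$

Together with (5), this proves (a). For $\mathbb R^{2k}$, take $M$ to be a large ball. In (b), the $(k-1)$-skeleton is null-homotopic inside $K$, so the hypothesis of (a) holds. Moreover $\mathcal S(K)=\mathcal S$, so (6) proves (b). ∎
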